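\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\setenumerate[0]{label=(\roman*)}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Supp}{Supp}

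\begin{document}
\title[Random walks on the torus and moment conditions]{Random walks on the torus under optimal moment conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the quantitative equidistribution theorem of Bourgain, Furman, Lindenstrauss and Mozes for all random walks by toral automorphisms having a semisimple Zariski closure and a finite first moment. The exponential moment required in earlier work is replaced by an additive error term, which has the right order of magnitude for polynomial tails. No weaker moment condition ensures equidistribution. In contrast, the classification of stationary measures needs no moment condition at all. In particular the action of $\SL_d(\Z)$ on the torus is stiff for every generating measure, as suggested by Furstenberg.
\end{abstract}

\maketitle

\section{Introduction}

Fix $d\geq2$ and a probability measure $\mu$ on $\GL_d(\Z)$. Write $\Gamma_\mu$ for the semigroup and $\Gamma$ for the group generated by $\Supp(\mu)$. Let $G$ be their Zariski closure in $\GL_d(\R)$ and $G^\circ$ its identity component. Let $(g_i)_{i\geq1}$ be independent with law $\mu$. For a point $x$ of $\T^d=\R^d/\Z^d$, the law of $g_n\dotsm g_1x$ is
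\[\nu_n=\mu^{*n}*\delta_x.\]

The known equidistribution theorems for $\nu_n$ make two assumptions: an algebraic one on $G$, and a moment condition on $\mu$. The first has been weakened several times. In this article we determine what is needed of the second. Recall that $\mu$ has a \emph{finite exponential moment} if $\int\norm g^\tau\dd\mu(g)<\infty$ for some $\tau>0$, and a \emph{finite first moment} if
\[\ell=\int\log\norm g\dd\mu(g)<\infty.\]

\subsection{Quantitative equidistribution}
We begin with the known result in the irreducible case.

\begin{thm}[\cite{BFLM,He,HS1,HS2}]\label{thm:known}
Assume that $\mu$ has a finite exponential moment and that $\Gamma$ acts strongly irreducibly on $\R^d$, with top Lyapunov exponent $\chi$. For every $\lambda\in(0,1)$ there is $C$ such that, if $a\in\Z^d\setminus\{0\}$ and $t\in(0,\frac12)$ satisfy
\[\abs{\hat\nu_n(a)}\geq t\quad\text{and}\quad n\geq C\log\frac{\norm a}t,\]
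then $x$ is within $e^{-\lambda\chi n}$ of a rational point of denominator at most $(\norm a/t)^C$.
\end{thm}

Bourgain, Furman, Lindenstrauss and Mozes~\cite{BFLM} proved this for proximal $\Gamma$. He~\cite[Theorem~1.5]{He} replaced proximality by a Schubert condition together with a divisibility condition. He and de Saxc\'e removed these conditions~\cite{HS1} and then treated every semisimple $G$~\cite[Theorem~1.1]{HS2}. All these works require an exponential moment.

Under a first moment, the available results are qualitative. They hold on general homogeneous spaces, for semisimple groups without compact factors. Building on the measure classification of Eskin and Lindenstrauss~\cite{EL}, B\'enard and de Saxc\'e~\cite{BS} proved that the Ces\`aro averages of $\nu_n$ converge. B\'enard~\cite{Benard} removed the averaging for aperiodic $\mu$ having two convolution powers that are not mutually singular. To our knowledge, neither a rate nor the convergence of $\nu_n$ itself for general $\mu$ was known without an exponential moment.

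Assume that $\mu$ has a finite first moment and that $G$ is semisimple, by which we mean that $G^\circ$ is. Decompose
\[\R^d=V_0\oplus V_1\oplus V_2\oplus\dotsb,\]
where $V_j$ is the sum of the irreducible $G$-submodules with top Lyapunov exponent $\chi_j$, and $0=\chi_0<\chi_1<\dotsb$. Only $V_0$ is allowed to be zero. By Furstenberg's positivity theorem (see~\cite[Chapters 4 and 5]{BQ}), $V_0$ is the largest submodule on which $G$ acts through a compact group. Write $v_j$ for the component in $V_j$ of a vector $v$. For $\eps>0$, put
\[\Delta_\eps(n)=\PP\Bigl[\,\sum_{i=1}^n\log\norm{g_i}>(\ell+\eps)n\Bigr].\]
This tends to $0$, by the law of large numbers. Our main result is the following.

\begin{thm}\label{thm:main}
Assume that $\mu$ has a finite first moment and that $G$ is semisimple. For every $\lambda\in(0,1)$ there are $C,\eps>0$ with the following property. Let $x\in\T^d$, $a\in\Z^d\setminus\{0\}$ and $t\in(0,\frac12)$ satisfy
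\[\abs{\hat\nu_n(a)}\geq t+\Delta_\eps(n)\quad\text{and}\quad n\geq C\log\frac{\norm a}t.\]
Then $x=\frac pq+w+v \bmod \Z^d$ with $p\in\Z^d$, an integer $q\geq1$ and $v,w\in\R^d$, where $a\gamma G^\circ w=\{0\}$ for some $\gamma\in G$, and
\[\max(q,\norm{v_0})\leq\Bigl(\frac{\norm a}t\Bigr)^C,\qquad\norm{v_j}\leq e^{-\lambda\chi_jn}\quad\text{for }j\geq1.\]
\end{thm}

The bounds on $q$ and $v$ are those known under an exponential moment. Under that assumption $\Delta_\eps(n)$ decays exponentially and is absorbed in $t$, so Theorem~\ref{thm:main} contains Theorem~\ref{thm:known} and \cite[Theorem~1.1]{HS2}.

Call $x$ \emph{Diophantine} if there is $M$ such that $d(x,\frac pq)\geq(2q)^{-M}$ for all $p\in\Z^d$ and $q\geq1$.

\begin{coro}\label{cr:irr}
Assume that $\mu$ has a finite first moment and that $\Gamma$ acts strongly irreducibly on $\R^d$.
\begin{enumerate}
\item Theorem~\ref{thm:known} holds with the hypothesis $\abs{\hat\nu_n(a)}\geq t+\Delta_\eps(n)$, for some $\eps=\eps(\mu,\lambda)>0$.
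\item For every irrational $x$, the measures $\nu_n$ converge to the Haar measure.
\item If $x$ is Diophantine, there are $c,\eps>0$ such that for large $n$,
\[\abs{\hat\nu_n(a)}\leq e^{-cn}+\Delta_\eps(n)\quad\text{whenever }0<\norm a\leq e^{cn}.\]
\end{enumerate}
\end{coro}

\subsection{Optimality}
Neither the first moment nor the error term can be dispensed with, even for the full group $\SL_d(\Z)$.

\begin{thm}\label{thm:sharp}
For every $d\geq2$ there is a Diophantine point $x\in\T^d$ with the following properties.
\begin{enumerate}
\item Let $\psi\colon\R_+\to\R_+$ be nondecreasing with $\psi(s)=o(s)$. There is $\mu$ with $\Gamma_\mu=\SL_d(\Z)$ and $\int\psi(\log\norm g)\dd\mu(g)<\infty$ such that a subsequence of $(\nu_n)$ converges to $\delta_0$.
\item Let $b>1$. There is $\mu$ with $\Gamma_\mu=\SL_d(\Z)$ and $\mu\{\log\norm g>s\}\asymp s^{-b}$ such that, for every fixed $\eps>0$ and all large $n$,
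\[\max_{0<\norm a_\infty\leq n^b}\abs{\hat\nu_n(a)}\asymp n^{1-b}\asymp\Delta_\eps(n).\]
\end{enumerate}
\end{thm}

\subsection{Stationary measures}
Furstenberg~\cite{Furstenberg} calls an action \emph{$\mu$-stiff} if every $\mu$-stationary probability measure is invariant. He proved that the action of $\SL_d(\Z)$ on $\T^d$ is stiff for certain $\mu$, and suggested that it is stiff for every generating $\mu$ (see the introduction of~\cite{BFLM}). This was proved for finite exponential moment in~\cite{BFLM}, for finite support by a different method by Benoist and Quint~\cite{BQ1}, and for finite first moment in~\cite{EL}. Although equidistribution fails beyond the first moment, stiffness does not.

A \emph{torsion coset} is a translate of a subtorus of $\T^d$, possibly trivial, by a rational point.

\begin{thm}\label{thm:stiff}
Let $\mu$ be any probability measure on $\GL_d(\Z)$. Assume that $G$ is semisimple and that no nonzero vector of $\R^d$ has a bounded $\Gamma$-orbit. Then every $\mu$-stationary probability measure on $\T^d$ is $\Gamma$-invariant. It is a countable convex combination of Haar measures of torsion cosets having a finite $\Gamma$-orbit.
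\end{thm}

If $\Gamma$ acts strongly irreducibly on $\R^d$, the hypotheses hold and these cosets are $\T^d$ and the rational points. We do not address groups $G$ that are not semisimple.

\subsection{Organisation of the article}
Our one input from additive combinatorics is a Fourier decay theorem of~\cite{HS2}. We simplify its hypotheses in Section~\ref{sc:decay}.

In Section~\ref{sc:regular} we prove an equidistribution theorem for products of independent matrices that need not have the same law. As in~\cite{BFLM,HS1,HS2}, we combine Fourier decay in a range of frequencies with a backward analysis of the walk. We replace the granulation and drift function arguments of those papers by a count of large Fourier coefficients, based on the Hal\'asz--Montgomery inequality.

In Section~\ref{sc:torus} we condition on the large steps of the walk. We find a time from which they are negligible at all scales at once, and deduce Theorem~\ref{thm:main}. Theorem~\ref{thm:stiff} is proved in Section~\ref{sc:stiff} and Theorem~\ref{thm:sharp} in Section~\ref{sc:examples}.

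\subsection{Notation convention}
We write $\ee(u)=e^{2\pi iu}$. Frequencies $a\in\Z^d$ are row vectors and $\hat\nu(a)=\int\ee(ay)\dd\nu(y)$. Matrices carry the operator norm, so that $\norm g\geq1$ and $\norm{g^{-1}}\leq\norm g^d$ for $g\in\GL_d(\Z)$. The symbols $\ll$, $\asymp$ and $O(\cdot)$ have their usual meaning, and implied constants may depend on $\mu$.

\section{Fourier decay of multiplicative convolutions}\label{sc:decay}

In this section $E$ is a normed semisimple real algebra of finite dimension $D$, and $\det_E(y)$ is the determinant of the multiplication by $y$ on $E$. Say that a random variable $X\in E$ is \emph{$(\eps,\kappa)$-spread at scale $\delta$} if $\norm X\leq\delta^{-\eps}$ and
\begin{equation}\label{eq:spread}
\PP\bigl[\abs{f(X)-b}<\rho\bigr]\leq\delta^{-\eps}\rho^\kappa
\end{equation}
for all $f\in E^*$ of norm $1$, all $b\in\R$ and all $\rho\in[\delta,1]$.

\begin{thm}[He--de Saxc\'e {\cite[Theorem~2.1]{HS2}}]\label{thm:HS}
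Given $\kappa>0$, there are $s\geq1$ and $\eps\in(0,1)$ such that the following holds for every $\tau\in(0,\eps\kappa)$ and all small enough $\delta>0$. Let $Z_1,\dotsc,Z_s$ be independent and $(\eps,\kappa)$-spread at scale $\delta$. Assume that
\begin{equation}\label{eq:det}
\PP\bigl[\abs{\det\nolimits_E(Z_i-y)}\leq\delta^\eps\bigr]\leq\delta^\tau\quad\text{for all $i$ and all $y\in E$}.
\end{equation}
Then $\abs{\EE\,\ee(\xi(Z_1\dotsm Z_s))}\leq\delta^{\eps\tau}$ for every $\xi\in E^*$ of norm $\delta^{-1}$.
\end{thm}

The condition on the determinant can be dropped.

\begin{coro}\label{cr:decay}
Given $\kappa\in(0,1)$, there are $s\geq1$ and $\eps_1,\tau_1>0$ such that the following holds for all small enough $\delta$. If $X_1,\dotsc,X_s$ are independent and $(\eps_1,\kappa)$-spread at scale $\delta$, then $\abs{\EE\,\ee(\xi(X_1\dotsm X_s))}\leq\delta^{\tau_1}$ for every $\xi\in E^*$ of norm $\delta^{-1}$.
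\end{coro}

\begin{proof}
Take $s,\eps$ from Theorem~\ref{thm:HS}, and put $\eps_1=\eps\kappa/(8D)$ and $\tau=\eps\kappa/(2^{D+2}D)$. Let $Z_i$ be a sum of $D$ independent copies of $X_i-X_i'$, where $X_i'$ is an independent copy of $X_i$. H\"older's inequality, applied once in each variable, gives
\[\abs{\EE\,\ee(\xi(X_1\dotsm X_s))}^{(2D)^s}\leq\EE\,\ee(\xi(Z_1\dotsm Z_s)).\]
Inequality \eqref{eq:spread} persists when an independent variable is added. Hence each $Z_i$ is $(\eps,\kappa)$-spread, and it suffices to check \eqref{eq:det}.

Write $Z_i=U_1+\dotsb+U_D$ with independent $U_k$ satisfying \eqref{eq:spread} with exponent $\eps_1$. Let $P$ be the probability in \eqref{eq:det}, and let $U_k^0,U_k^1$ be independent copies of $U_k$. By $D$ applications of the Cauchy--Schwarz inequality, with probability at least $P^{2^D}$ we have
\[\abs{\det\nolimits_E(U_1^{\omega_1}+\dotsb+U_D^{\omega_D}-y)}\leq\delta^\eps\quad\text{for all }\omega\in\{0,1\}^D.\]
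The alternating sum of these determinants is $T(U_1^0-U_1^1,\dotsc,U_D^0-U_D^1)$, where $T$ is the nonzero symmetric $D$-linear form with $T(u,\dotsc,u)=D!\det_E(u)$. So this value of $T$ is at most $2^D\delta^\eps$ in modulus.

On the other hand, put $\rho=\delta^{\eps/(2D)}$. Substituting $U_k^0-U_k^1$ in one variable of a multilinear form multiplies its norm by at least $\rho$, except with probability $\delta^{-\eps_1}\rho^\kappa$. To see this, evaluate the other variables at unit vectors realising the norm and use \eqref{eq:spread}. Since $\rho^D\norm T>2^D\delta^\eps$ for small $\delta$, we get $P^{2^D}\leq D\delta^{-\eps_1}\rho^\kappa\leq\delta^{2^D\tau}$.
\end{proof}

\section{Regular sequences}\label{sc:regular}

In this section and the next, $\mu$ has a finite first moment and $G$ is semisimple. We assume that $G$ is infinite, since otherwise $V_0=\R^d$ and Theorem~\ref{thm:main} is trivial.

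\subsection{The algebra generated by the walk}
Let $Y$ have law $\mu^{*L}$. The law of large numbers for irreducible representations \cite[Theorem~4.28]{BQ}, applied to the summands of $V_j$, gives as $L\to\infty$
\begin{equation}\label{eq:LLN}
\frac1L\log\norm{Y_{|V_j}}\to\chi_j\quad\text{and}\quad\frac1L\log\frac{\norm{Yv}}{\norm v}\to\chi_j
\end{equation}
in $L^1$, uniformly in $v\in V_j\setminus\{0\}$.

Put $\Gamma^\circ=\Gamma\cap G^\circ$. Let $V'$ be the $G^\circ$-invariant complement of the space of $G^\circ$-fixed vectors. It is rational, $G$-invariant, and contains $V_j$ for $j\geq1$. Let $E\subset\End(V')$ be the semisimple algebra spanned by the restrictions of the elements of $G^\circ$, and put $D=\dim E$. An element of $G^\circ$ and its image in $E$ are denoted by the same letter. The $\Z$-span $\Lambda$ of $\Gamma^\circ$ is a subring and a lattice of $E$. Let $\Lambda^*\subset E^*$ be the dual lattice. We let $E$ act on $E^*$ by $(u\xi)(M)=\xi(Mu)$.

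The differences of elements of $G^\circ$ span an ideal of $E$, and $G^\circ$ acts trivially on the quotient. Every simple $E$-module occurs in $V'$, which has no nonzero fixed vector. Therefore
\begin{equation}\label{eq:span}
\text{the differences $h-h'$, with $h,h'\in G^\circ$, span $E$.}
\end{equation}

If an isomorphism of $G^\circ$-submodules sends $v\neq0$ to $v'$, then $\norm{gv}\asymp\norm{gv'}$ for $g\in G$. By \eqref{eq:LLN}, each $G^\circ$-isotypic component of $V'$ thus lies in a single $V_j$. So the projection $\pi_j$ of $V'$ onto $V_j\cap V'$ belongs to the centre of $E$. Choose a Euclidean structure on $V'$ for which the isotypic components are orthogonal and $G$ acts isometrically on $V_0\cap V'$. Give $E$ the operator norm and $E^*$ the dual norm. For $\tau\in\R$ and $\xi\in E^*$ put
\[z_\tau=\sum_je^{\chi_j\tau}\pi_j\in E,\qquad\abs\xi_\tau=\norm{z_\tau\xi}=\sum_je^{\chi_j\tau}\norm{\pi_j\xi}.\]

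A nonzero $p\in\Lambda^*$ cannot satisfy $\pi_0p=p$. Otherwise its $\Gamma^\circ$-orbit would be bounded, hence finite, and $p$ would be fixed by $G^\circ$, contrary to \eqref{eq:span}. Being a central idempotent of an algebra defined over $\Q$, the element $\pi_0$ has algebraic coordinates. Liouville's inequality then gives a constant $C_0$ with
\begin{equation}\label{eq:liouville}
\norm{p-\pi_0p}\gg\norm p^{-C_0}\quad\text{for all }p\in\Lambda^*\setminus\{0\}.
\end{equation}

Fix $\kappa\in(0,1)$. It will be chosen in Section~\ref{sc:torus} in terms of $\mu$ alone. Let $h_1,\dotsc,h_r$ be independent random elements of $\Gamma^\circ$, with arbitrary laws. For an interval of integers $I\subset[1,r]$, let $h_I$ be the product of the $h_i$, $i\in I$, in increasing order.

\begin{defi}
Let $\eps,c>0$. An interval $I$ is \emph{tame} if the component of $z_{-\abs I}h_I$ in each simple ideal of $E$ has norm in $[e^{-\eps r},e^{\eps r}]$. In that case we also call the value of $h_I$ tame. The sequence $(h_1,\dotsc,h_r)$ is \emph{$(\eps,c)$-regular} if
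\begin{itemize}
\item[(R1)] with probability at least $1-e^{-cr}$, all intervals $I\subset[1,r]$ are tame;
\item[(R2)] $\PP[h_I\in W]\leq e^{\eps r-\kappa\abs I}$ for all intervals $I\subset[1,r]$ and all proper affine subspaces $W\subset E$.
\end{itemize}
\end{defi}

An initial segment of length $r'$ of such a sequence is $(\eps r/r',c)$-regular. Put $K=d(1+\max_j\chi_j)$. We have $\abs\xi_{\tau+k}\leq e^{Kk}\abs\xi_\tau$ for $k\geq0$, and for tame $I$,
\begin{equation}\label{eq:tame}
\norm{h_I^{\pm1}}\leq e^{K(\abs I+\eps r)},\qquad\abs{h_I\xi}_\tau\leq e^{\eps r}\abs\xi_{\tau+\abs I}.
\end{equation}
We study the $\Lambda^*$-periodic functions
\[\Psi_k(\theta)=\EE\,\ee\bigl(\theta(h_1\dotsm h_k)\bigr),\qquad\theta\in E^*.\]
For $k<k'$ they satisfy
\begin{equation}\label{eq:back}
\Psi_{k'}(\theta)=\EE\,\Psi_k\bigl(h_{(k,k']}\theta\bigr).
\end{equation}

\subsection{Fourier decay in a window}
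Since the matrices are integral, (R2) implies non-concentration near affine subspaces. The same principle is used in~\cite{HS1,HS2}.

\begin{lemm}\label{lm:nc}
There is $C_1\geq2$, depending only on $\mu$, such that the following holds for every $(\eps,c)$-regular sequence of length $r$. Let $I\subset[1,r]$ be an interval and $\mathcal N_I$ the event that all its subintervals are tame. For $f\in E^*$ of norm $1$, $b\in\R$ and $\rho\in[e^{-\abs I},1]$,
\[\PP\bigl[\mathcal N_I\text{ and }\abs{f(z_{-\abs I}h_I)-b}<\rho\bigr]\leq6e^{2\eps r}\rho^{\kappa/C_1}.\]
\end{lemm}

\begin{proof}
Let $1\leq k\leq\abs I/2$. Put $H=e^{K(k+\eps r)}$ and $w=c_0H^{-D}$, with $c_0>0$ a small constant. Let $\phi\in E^*\setminus\{0\}$. The points $u\in\Lambda$ with $\norm u\leq H$ and $\abs{\phi(u)-b}<w\norm\phi$ lie in a proper affine subspace, because a simplex with such vertices has volume $O(c_0)$. By (R2), for every interval $I'$ of length $k$ and every $b\in\R$,
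\begin{equation}\label{eq:slab}
\PP\bigl[I'\text{ is tame and }\abs{\phi(h_{I'})-b}<w\norm\phi\bigr]\leq e^{\eps r-\kappa k}.
\end{equation}

Write $h_I=uBv$, where $u$ and $v$ are the products of the first $k$ and the last $k$ factors. Condition on a tame value of $B$. Consider the bilinear form $F(u,v)=f(uz_{-\abs I}Bv)$ on $E\times E$. The restriction of $f$ to some simple ideal $E'$ has norm $\gg1$, and the component of $z_{-\abs I}B$ in $E'$ has norm at least $e^{-\eps r-2Kk}$. We have $E'yE'=E'$ for all nonzero $y\in E'$. By compactness it follows that $\norm F\gg e^{-\eps r-2Kk}$.

Apply \eqref{eq:slab} first to $v$, with $\phi=F(u_0,\cdot)$ for a unit vector $u_0$ realising $\norm F$. Then apply it to $u$, with $\phi=F(\cdot,v)$. On $\mathcal N_I$, outside an event of probability $2e^{\eps r-\kappa k}$, we obtain
\[\abs{F(u,v)-b}\geq w^2\norm F\geq e^{-C_1(k+\eps r)}\]
for a suitable $C_1\geq2$. The lemma follows by taking $k=\lfloor C_1^{-1}\log\frac1\rho-\eps r\rfloor$. If this integer is less than $1$, the claimed bound exceeds $1$.
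\end{proof}

\begin{lemm}\label{lm:window}
There is $\alpha_0\in(0,1)$ such that for every $\alpha\in(0,\alpha_0)$ there is $\eps_0(\alpha)>0$ with the following property. Given $c>0$, there is $c_1>0$ such that for large $r$, every $(\eps_0(\alpha),c)$-regular sequence of length $r$ satisfies
\[\abs{\Psi_r(\xi)}\leq e^{-c_1r}\quad\text{whenever}\quad e^{\alpha r}\leq\abs\xi_r\leq e^{\alpha_0r}.\]
\end{lemm}

\begin{proof}
Take $s,\eps_1,\tau_1$ from Corollary~\ref{cr:decay} applied to $\kappa/C_1$. Put $\alpha_0=1/(2s)$, $\eps_0=\alpha\eps_1/3$ and $\delta=1/\abs\xi_r$. Cut $[1,r]$ into consecutive intervals $I_1,\dotsc,I_s$ of length at least $\alpha_0r$, so that $\delta\geq e^{-\abs{I_i}}$. With $X_i=z_{-\abs{I_i}}h_{I_i}$ we have
\[\xi(h_1\dotsm h_r)=(z_r\xi)(X_1\dotsm X_s),\qquad\norm{z_r\xi}=\delta^{-1}.\]
Condition each $X_i$ on $\mathcal N_{I_i}$. This preserves independence and, by (R1), changes $\Psi_r(\xi)$ by at most $2e^{-cr}$. For large $r$ we have $12e^{2\eps_0r}\leq\delta^{-\eps_1}$. By Lemma~\ref{lm:nc} the conditioned variables are therefore $(\eps_1,\kappa/C_1)$-spread at scale $\delta$. Hence $\abs{\Psi_r(\xi)}\leq e^{-\alpha\tau_1r}+2e^{-cr}$.
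\end{proof}

\subsection{Large Fourier coefficients}
We now show that $\Psi_r$ is exponentially small away from the rational points.

\begin{prop}\label{pr:minor}
For every $\beta>0$ there is $\eps>0$ with the following property. Given $c>0$, there is $c_2>0$ such that for large $r$ and every $(\eps,c)$-regular sequence of length $r$, the inequality $\abs{\Psi_r(\theta)}\geq e^{-c_2r}$ implies
\[\theta=\frac pq+\xi\quad\text{with}\quad p\in\Lambda^*,\quad1\leq q\leq e^{\beta r},\quad\abs\xi_r\leq e^{\beta r}.\]
\end{prop}

\begin{proof}
We may assume $\beta<1$. Put
\[\alpha=\tfrac14\min(\alpha_0,\beta),\qquad\beta_1=\frac\beta{12DK},\qquad\eta=\frac{\alpha_0}{8K},\]
and fix $J$ with $(1+\eta)^{-J}\leq\kappa\beta_1/(8DK)$. Let $k=\lfloor\beta_1r\rfloor$, and define
\[r_j=\bigl\lceil(1+\eta)^{j-J}(r-k)\bigr\rceil,\qquad0\leq j\leq J.\]
Then $r_{j+1}-r_j\leq\eta r_j+1$ and $r_j\geq\eta_0r$, where $\eta_0=\frac12(1+\eta)^{-J}$. Choose
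\[\eps=\min\Bigl(\eta_0\eps_0(\alpha),\frac{\alpha_0\eta_0}{8K},\frac{\kappa\beta_1}8\Bigr).\]
Lemma~\ref{lm:window} then applies to each $\Psi_{r_j}$. Put $t=e^{-2c_2r}$, with $c_2$ so small that for large $r$,
\[t\geq2e^{-cr},\qquad t^2\geq2e^{-c_1\eta_0r},\qquad t^{3J+1}\geq e^{-\kappa\beta_1r/8}.\]

Consider the sets
\[S_j=\{\theta\in E^*\mid\abs{\Psi_{r_j}(\theta)}\geq2^jt\},\qquad U_j=\Lambda^*+\{\xi\mid\abs\xi_{r_j}\leq e^{\alpha r_j}\}.\]
Let $N_j$ be the largest size of a subset of $S_j$ in which no two distinct elements differ by an element of $U_j$. Then $S_j$ is covered by $N_j$ translates of $U_j$. Since $U_0$ contains the $e^{-Kr_0}$-neighbourhood of $\Lambda^*$,
\[N_0\ll e^{DKr_0}\ll e^{\kappa\beta_1r/8}.\]
By \eqref{eq:back} and (R1), if $r_j<r'\leq r$ and $\abs{\Psi_{r'}(\theta)}\geq2^{j+1}t$, then
\begin{equation}\label{eq:pull}
\PP\bigl[(r_j,r']\text{ is tame and }h_{(r_j,r']}\theta\in S_j\bigr]\geq t/2.
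\end{equation}

We claim that
\begin{equation}\label{eq:count}
N_{j+1}\leq4t^{-3}N_j.
\end{equation}
Take a set realising $N_{j+1}$ and average \eqref{eq:pull} over it, with $r'=r_{j+1}$. We find a tame value $g$ of $h_{(r_j,r_{j+1}]}$ which sends at least $tN_{j+1}/2$ of its elements into $S_j$. Among these, a set $X$ with $\abs X\geq tN_{j+1}/(2N_j)$ is sent into a single translate $\theta_*+U_j$. As $g^{-1}$ preserves $\Lambda^*$, we may change each element of $X$ by an element of $\Lambda^*$ and write it as $g^{-1}\theta_*+g^{-1}\xi$ with $\abs\xi_{r_j}\leq e^{\alpha r_j}$. By \eqref{eq:tame} and the choice of the parameters,
\[\abs{g^{-1}\xi}_{r_{j+1}}\leq e^{2K(\eta r_j+1)+K\eps r+\alpha r_j}\leq e^{2K+5\alpha_0r_j/8}\leq\tfrac12e^{\alpha_0r_{j+1}}.\]
Thus distinct $\theta,\theta'\in X$ satisfy $e^{\alpha r_{j+1}}<\abs{\theta-\theta'}_{r_{j+1}}\leq e^{\alpha_0r_{j+1}}$. Lemma~\ref{lm:window} gives $\abs{\Psi_{r_{j+1}}(\theta-\theta')}\leq t^2/2$. Choose $\zeta_\theta$ of modulus $1$ with $\zeta_\theta\Psi_{r_{j+1}}(\theta)\geq t$. By the Cauchy--Schwarz inequality,
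\[\abs X^2t^2\leq\EE\,\Bigl\lvert\sum_{\theta\in X}\zeta_\theta\,\ee\bigl(\theta(h_1\dotsm h_{r_{j+1}})\bigr)\Bigr\rvert^2\leq\abs X+\tfrac12\abs X^2t^2.\]
So $\abs X\leq2t^{-2}$, which proves \eqref{eq:count}.

Now let $\abs{\Psi_r(\theta)}\geq e^{-c_2r}$. For large $r$ this is at least $2^{J+1}t$. By \eqref{eq:pull} and \eqref{eq:count}, there is a set $\mathcal A$ of tame values of $h_{(r-k,r]}$ such that $\mathcal A\theta$ lies in one translate of $U_J$, and whose probability is at least
\[\frac t{2N_J}\gg4^{-J}e^{-\kappa\beta_1r/4}.\]
For large $r$ this exceeds $e^{\eps r-\kappa k}$. By (R2), $\mathcal A$ is contained in no proper affine subspace. Hence $\mathcal A-\mathcal A$ contains a basis $u_1,\dotsc,u_D$ of $E$. These elements lie in $\Lambda$, have norm at most $2e^{2K\beta_1r}$, and satisfy
\[u_i\theta=p_i+\xi_i\quad\text{with}\quad p_i\in\Lambda^*,\quad\abs{\xi_i}_{r-k}\leq2e^{\alpha r}.\]
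By Cramer's rule, $q\cdot1=\sum n_iu_i$ for integers $q\geq1$ and $n_i$ of size $O(e^{\beta r/6})$. Therefore $\theta=p/q+\xi$, with $p=\sum n_ip_i$ and $\xi=\sum n_i\xi_i/q$. Finally, $\abs\xi_r\ll e^{Kk+\beta r/6+\alpha r}\leq e^{\beta r/2}$.
\end{proof}

\subsection{The size of the denominator}
When the sequence is regular at all scales, the denominator can be read off at the smallest one.

\begin{prop}\label{pr:major}
For every $\beta>0$ there is $\eps>0$ such that, given $c,r_*>0$, the following holds for some $C$. Assume that $(h_1,\dotsc,h_r)$ is $(\eps,c)$-regular for every $r\in[r_*,n]$. If $t\in(0,\frac12)$, $n\geq C\log\frac1t$ and $\abs{\Psi_n(\theta)}\geq t$, then $\theta=p/q+\xi$ with $p\in\Lambda^*$ and
\begin{equation}\label{eq:major}
1\leq q\leq t^{-C},\qquad\norm{\pi_0\xi}\leq t^{-C},\qquad\abs\xi_n\leq e^{\beta n}.
\end{equation}
\end{prop}

\begin{proof}
We may assume $8\beta(1+C_0)<\chi_1$. Take $\eps\leq\beta$ as in Proposition~\ref{pr:minor}. Let $r_0=\lceil C'\log\frac1t\rceil$, with $C'$ so large that $r_0\geq r_*$, that Proposition~\ref{pr:minor} applies to all $r\geq r_0$, and that
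\[e^{-c_2r_0}\leq t/2,\qquad\sum_{r\geq r_0}e^{-cr}\leq t/2.\]
Put $r_{j+1}=\min(2r_j,n)$, stopping at $r_J=n$.

Set $\theta_J=\theta$ and proceed downwards. By \eqref{eq:back} and (R1) for the length $r_{j+1}$, there is a tame value $f_j$ of $h_{(r_j,r_{j+1}]}$ such that $\theta_j=f_j\theta_{j+1}$ satisfies
\[\abs{\Psi_{r_j}(\theta_j)}\geq\abs{\Psi_{r_{j+1}}(\theta_{j+1})}-e^{-cr_{j+1}}.\]
All these numbers are at least $t/2$. So Proposition~\ref{pr:minor} gives $\theta_j=p_j/q_j+\xi_j$, with $q_j$ and $\abs{\xi_j}_{r_j}$ at most $e^{\beta r_j}$. The element
\[p=q_jq_{j+1}(\xi_j-f_j\xi_{j+1})=q_jf_jp_{j+1}-q_{j+1}p_j\]
lies in $\Lambda^*$, and $\abs p_{r_j}\leq2e^{7\beta r_j}$ by \eqref{eq:tame}. Thus
\[\norm p\leq2e^{7\beta r_j},\qquad\norm{p-\pi_0p}\leq2e^{(7\beta-\chi_1)r_j}.\]
If $C'$ is large, \eqref{eq:liouville} forces $p=0$.

With $f=f_0\dotsm f_{J-1}\in\Gamma^\circ$, it follows that $p_J/q_J=f^{-1}p_0/q_0$ and $\xi_J=f^{-1}\xi_0$. So $p_J/q_J\in q_0^{-1}\Lambda^*$ and $\norm{\pi_0\xi_J}=\norm{\pi_0\xi_0}$. Both $q_0$ and $\norm{\pi_0\xi_0}$ are at most $e^{\beta r_0}\leq t^{-C}$.
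\end{proof}

\section{Random walk on the torus}\label{sc:torus}

Fix representatives in $\Gamma$ of the cosets of $G^\circ$. Write
\[g_1\dotsm g_n=\gamma h,\qquad\text{with $\gamma$ a representative and $h\in\Gamma^\circ$}.\]
This product has law $\mu^{*n}$. Theorem~\ref{thm:main} will be deduced from the following statement.

\begin{thm}\label{thm:core}
For every $\beta>0$ there are $C,\eps>0$ with the following property. For each representative $\gamma$, let $\theta_\gamma\in E^*$ and let $\zeta_\gamma$ be a complex number of modulus $1$. If $t\in(0,\frac12)$, $n\geq C\log\frac1t$ and
\[\bigl\lvert\EE\,\zeta_\gamma\ee(\theta_\gamma(h))\bigr\rvert\geq t+\Delta_\eps(n),\]
then some $\theta_\gamma$ can be written $p/q+\xi$, with $p\in\Lambda^*$ and \eqref{eq:major}.
\end{thm}

\subsection{A spectral gap}
Let $G$ act on $\End(V')\oplus\R$, by left multiplication on the first summand and trivially on the second. The group $\Gamma$ preserves the lattice $\End(\Z^d\cap V')\oplus\Z$. In the exterior algebra of this space, let $\mathcal M$ be the $G^\circ$-invariant complement of the $G^\circ$-fixed vectors. Let $\mathcal M_\Z$ be the projection to $\mathcal M$ of the integral lattice. It is a $\Gamma$-invariant lattice.

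\begin{lemm}\label{lm:gap}
There is $\kappa_0\in(0,1)$ such that for large $L$, the operator defined by $\mu^{*L}$ on $\ell^2(\mathcal M_\Z\setminus\{0\})$ has norm at most $e^{-2\kappa_0L}$.
\end{lemm}

\begin{proof}
We use a theorem of Bekka and Guivarc'h \cite[Theorem~1]{BG}, in its dual form. A group of automorphisms of a lattice $\mathcal M_\Z$ has almost invariant vectors in $\ell^2(\mathcal M_\Z\setminus\{0\})$ only if it acts on some nonzero invariant rational subspace through a virtually abelian group. The semisimple group $G^\circ$ would act trivially on such a subspace, so $\Gamma$ has no almost invariant vectors.

Suppose that the operator defined by $\mu$ has spectral radius $1$. Then it has an approximate eigenvalue $\zeta$ of modulus $1$, with unit vectors $\phi_k$. We get $\int\norm{g\phi_k-\zeta\phi_k}^2\dd\mu(g)\to0$. So the functions $\abs{\phi_k}$ are almost invariant, a contradiction.
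\end{proof}

We use Section~\ref{sc:regular} with $\kappa=4^{-D}\kappa_0$.

\subsection{Freezing the large steps}
Let $\sigma>0$ be small and let $L$ be large in terms of $\sigma$. In this subsection, implied constants depend on $\mu$ only. Cut the product into blocks,
\[g_1\dotsm g_n=Y_0Y_1\dotsm Y_N,\]
where $Y_0$ has fewer than $L$ factors and each other block has exactly $L$. Let $s_i$ be the sum of $\log\norm g$ over the factors of $Y_i$. For $i\geq1$, call the block \emph{light} if $s_i\leq(\ell+1)L$, and \emph{heavy} otherwise.

Let $\gamma_i$ be the representative of the coset of $Y_i\dotsm Y_N$, and $\gamma_{N+1}=1$. Put $y_i=\gamma_i^{-1}Y_i\gamma_{i+1}\in\Gamma^\circ$. Then
\begin{equation}\label{eq:blocks}
\gamma=\gamma_0,\qquad h=y_0y_1\dotsm y_N,\qquad\log\norm{y_i^{\pm1}}\ll s_i+1.
\end{equation}

The \emph{skeleton} consists of the cosets of all blocks, the set of heavy indices, and the factors of $Y_0$ and of the heavy blocks. Given the skeleton, the $y_i$ are independent, and only the light ones are random.

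\begin{lemm}\label{lm:light}
Given the skeleton, each light $y_i$ has the following properties.
\begin{enumerate}
\item $\EE\log\norm{y_i{}_{|V_j\cap V'}}\leq(\chi_j+\sigma)L$, and $\EE\log\norm{y_iv}\geq(\chi_j-\sigma)L$ for all unit vectors $v\in V_j\cap V'$.
\item Its law has norm at most $e^{-\kappa_0L}$ as an operator on $\ell^2(\mathcal M_\Z\setminus\{0\})$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\bar\mu$ be the image of $\mu$ in the finite group $G/G^\circ$. The size of $\Supp(\bar\mu^{*L})$ is nondecreasing, hence eventually constant. From then on $\Supp(\bar\mu^{*(L+1)})=\Supp(\bar\mu^{*L})g$ for every $g\in\Supp(\bar\mu)$, so the smallest positive mass of $\bar\mu^{*L}$ is nondecreasing. It is therefore bounded below by some $\omega>0$.

For large $L$, a block is heavy with probability less than $\omega/2$. So the conditional law of a light $Y_i$ is at most $\frac2\omega\mu^{*L}$. Now (i) follows from \eqref{eq:LLN}. Since the operators involved have nonnegative matrices, (ii) follows from Lemma~\ref{lm:gap}.
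\end{proof}

Put $w_i=s_i$ for heavy blocks and $w_i=0$ for light ones. Call the skeleton \emph{good} if $s_0+\sum_{i\geq1}w_i\leq3\sigma^2n$.

The variables $s_i-w_i$, $i\geq1$, are independent and bounded. For large $L$ their mean is at least $(\ell-\sigma^2)L$. By Hoeffding's inequality, their sum is at least $(\ell-2\sigma^2)n$ except with exponentially small probability. Hence there is $c'>0$ such that for large $n$,
\begin{equation}\label{eq:good}
\PP[\text{the skeleton is not good}]\leq\Delta_{\sigma^2}(n)+e^{-c'n}.
\end{equation}

Fix a good skeleton. As in the rising sun lemma, let $i_0\in[0,N]$ maximise $\sum_{1\leq i\leq i_0}(w_i-\sigma L)$. The maximum is nonnegative, so
\begin{equation}\label{eq:sun}
i_0L\leq3\sigma n,\qquad\sum_{i_0<i\leq i_0+u}w_i\leq\sigma Lu\quad\text{for all }0\leq u\leq N-i_0.
\end{equation}
Put $n'=(N-i_0)L$. Define $h_1,\dotsc,h_{n'}$ by $h_{uL}=y_{i_0+u}$, and $h_i=1$ if $L$ does not divide $i$.

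\begin{lemm}\label{lm:regular}
Given $\eps>0$, let $\sigma$ be small enough and then $L$ large enough. There are $c,r_*>0$, independent of $n$ and of the good skeleton, such that $(h_1,\dotsc,h_r)$ is $(\eps,c)$-regular for all $r\in[r_*,n']$.
\end{lemm}

\begin{proof}
Let $r\geq L/\sigma$ and let $I\subset[1,r]$ be an interval. By \eqref{eq:blocks} and \eqref{eq:sun}, the heavy factors of $h_I$ contribute $O(\sigma r)$ in total to the logarithm of any norm. There are at most $\sigma r/L$ of them. So the number $n_I$ of light factors satisfies
\begin{equation}\label{eq:nI}
\bigl\lvert Ln_I-\abs I\bigr\rvert\leq2\sigma r.
\end{equation}

Consider a simple ideal of $E$, acting on an isotypic component contained in $V_j$, and fix a unit vector $v$ in that component. The norm of $h_I$ in this ideal lies between $\norm{h_Iv}$ and the product of the norms of the factors on $V_j\cap V'$. Each light factor changes the logarithm of either quantity by $O(L)$, and Lemma~\ref{lm:light}(i) controls the conditional mean of this change. By Azuma's inequality and \eqref{eq:nI}, the logarithm of the norm is $\chi_j\abs I+O(\sigma r)$, except with probability exponentially small in $r$. A union bound over the ideals and the intervals gives (R1).

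For (R2), let $\mathcal W$ be the set of proper affine subspaces of $E$ spanned by nonempty subsets of $\Gamma^\circ$. To $W\in\mathcal W$ attach the primitive integral Pl\"ucker vector of the linear span of $W\times\{1\}$, which is defined up to sign. Its component in $\mathcal M$ is nonzero. Otherwise $W$ would be $G^\circ$-invariant, and so would contain $G^\circ$, contrary to \eqref{eq:span}. Lemma~\ref{lm:light}(ii) and \eqref{eq:nI} therefore give
\begin{equation}\label{eq:WW}
\PP[h_IW'=W]\leq2e^{-\kappa_0Ln_I}\leq2e^{2\sigma r-\kappa_0\abs I}\quad\text{for }W,W'\in\mathcal W.
\end{equation}

We finish by a standard induction on the dimension. For $l<D$, let $P_l(u)$ be the supremum of $\PP[h_I\in W]$ over intervals $I\subset[1,r]$ with $\abs I\geq u$ and affine subspaces with $\dim W\leq l$. Put $P_{-1}=0$. It suffices to consider $W\in\mathcal W$. Split $I$ into halves, write $h_I=ff'$ accordingly, and let $\tilde f$ be an independent copy of $f$. By the Cauchy--Schwarz inequality,
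\[\PP[ff'\in W]^2\leq\PP[f'\in f^{-1}W\cap\tilde f^{-1}W].\]
The intersection has smaller dimension than $W$ unless $f^{-1}W=\tilde f^{-1}W$. By \eqref{eq:WW},
\[P_l(u)^2\leq P_{l-1}(\lfloor u/2\rfloor)+2e^{2\sigma r-\kappa_0\lfloor u/2\rfloor}.\]
By induction, $P_l(u)\ll\exp(2\sigma r-4^{-l-1}\kappa_0u)$. For $l=D-1$ this gives (R2), when $3\sigma\leq\eps$ and $r$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Apply Proposition~\ref{pr:major} to $\beta/2$. For the resulting regularity parameter choose $\sigma$, $L$, $c$ and $r_*$ by Lemma~\ref{lm:regular}. We prove the theorem with $\eps=\sigma^2$.

If $C$ is large, then $e^{-c'n}\leq t/2$. By \eqref{eq:good}, there is a good skeleton given which the expectation has modulus at least $t/2$. The skeleton determines $\gamma$ and $i_0$. The product $A=y_0\dotsm y_{i_0}$ is independent of $h_1,\dotsc,h_{n'}$ and takes finitely many values. For one of them, the form $\theta'(M)=\theta_\gamma(AM)$ satisfies $\abs{\Psi_{n'}(\theta')}\geq t/2$.

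By \eqref{eq:blocks}, \eqref{eq:sun} and goodness, $\log\norm{A^{-1}}$ and $n-n'$ are $O(\sigma n)$ for large $n$. Proposition~\ref{pr:major} gives a decomposition $\theta'=p'/q+\xi'$. Put $p(M)=p'(A^{-1}M)$ and $\xi(M)=\xi'(A^{-1}M)$. Then $\theta_\gamma=p/q+\xi$, with $p\in\Lambda^*$ and $\norm{\pi_0\xi}=\norm{\pi_0\xi'}$. Moreover
\[\abs\xi_n\leq\norm{A^{-1}}e^{K(n-n')}\abs{\xi'}_{n'}\leq e^{O(\sigma n)+\beta n/2}\leq e^{\beta n},\]
provided $\sigma$ was chosen small enough.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lift $x$ to $[0,1)^d$. Write $x=x'+x''$, with $x'\in V'$ and $x''\in V_0$ fixed by $G^\circ$. Define
\[\iota_\gamma\colon V'\to E^*,\qquad\iota_\gamma(y)(M)=a\gamma My.\]
Then $\hat\nu_n(a)=\EE\,\zeta_\gamma\ee(\theta_\gamma(h))$, with $\theta_\gamma=\iota_\gamma(x')$ and $\zeta_\gamma=\ee(a\gamma x'')$. Theorem~\ref{thm:core}, with $\beta=(1-\lambda)\chi_1/2$, gives $\gamma$ such that $\iota(x')=p/q+\xi$ with \eqref{eq:major}, where $\iota=\iota_\gamma$.

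The map $\iota$ is a morphism of $E$-modules defined over $\Q$. By semisimplicity there is a morphism $\jmath\colon E^*\to V'$ with $\iota\jmath\iota=\iota$. In fixed rational bases, the conditions on $\jmath$ form a linear system whose coefficients have bounded denominators and size $O(\norm a^2)$. By Cramer's rule we may take $\jmath$ rational, with entries and a common denominator of size $(2\norm a)^{O(1)}$.

Put $w=x'-\jmath\iota(x')$ and $v=\jmath(\xi)+x''$. Then $x=\jmath(p)/q+w+v$, and $\iota(w)=0$ means that $a\gamma G^\circ w=\{0\}$. The denominator of $\jmath(p)/q$ and the norm of $v_0=\jmath(\pi_0\xi)+x''$ are at most $(\norm a/t)^C$, after increasing $C$. For $j\geq1$,
\[\norm{v_j}=\norm{\jmath(\pi_j\xi)}\leq(2\norm a)^{O(1)}e^{(\beta-\chi_j)n}\leq e^{-\lambda\chi_jn},\]
because $n\geq C\log(2\norm a)$ with $C$ large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cr:irr}]
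We recall why $G$ is semisimple. The group $G^\circ$ acts irreducibly, so it is reductive. The centre $F$ of the $\Q$-algebra spanned by $\Gamma^\circ$ is $\Q$ or an imaginary quadratic field. On $\Gamma^\circ$ the determinant over $F$ takes its values in the finite group of units of $F$. It is thus trivial on $G^\circ$, and so the centre of $G^\circ$ is finite.

Since $\Gamma$ is infinite and discrete, $V_0=\{0\}$ and $V_1=\R^d$. Irreducibility also forces $w=0$ in Theorem~\ref{thm:main}. This proves (i). If $\abs{\hat\nu_n(a)}\geq2t$ for infinitely many $n$, then by (i) the point $x$ is a limit of rational points of bounded denominator. This proves (ii). For (iii), apply (i) with $t=e^{-cn}$ and $c$ small.
\end{proof}

\section{Stationary measures}\label{sc:stiff}

In this section $\mu$ satisfies the hypotheses of Theorem~\ref{thm:stiff}, and no moment condition is assumed. The idea is that the limit measures of a stationary measure are unchanged when a fixed word is inserted in the product. That word can then be averaged against an auxiliary measure of our choice.

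The semigroup $\Sigma=\Gamma_\mu\cap G^\circ$ is countable and Zariski dense in $G^\circ$. Choose a probability measure $\mu_0$ with support $\Sigma$ and a finite first moment. Let $E$ and $\Lambda$ be attached to $\mu_0$ as in Section~\ref{sc:regular}. By hypothesis $V_0=\{0\}$ for $\mu_0$, so $V'=\R^d$ and $\Lambda$ consists of integer matrices. Identify $\Hom(\Lambda,\T)$ with $E^*/\Lambda^*$. Letting $n\to\infty$ in Theorem~\ref{thm:core}, with $t$ fixed and $\beta<\chi_1$, we obtain
\begin{equation}\label{eq:weyl}
\int\ee(\theta(w))\dd\mu_0^{*n}(w)\to0\quad\text{for every }\theta\in\Hom(\Lambda,\T)\text{ of infinite order}.
\end{equation}

Let $\mathcal Y$ be the countable set of torsion cosets, and $m_Y$ the Haar probability measure of $Y\in\mathcal Y$. Let $\Omega$ be the compact metrisable group $\Hom(\Lambda,\T^d)$.

\begin{lemm}\label{lm:mixture}
Let $\Theta$ be a probability measure on $\Omega$. Assume that its image $\nu'$ under $\Phi\mapsto\Phi(w)$ is the same for all $w\in\Sigma$. Then $\nu'$ is a countable convex combination of the measures $m_Y$.
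\end{lemm}

\begin{proof}
For $\Phi\in\Omega$, let $A_\Phi$ be the group of those $a\in\Z^d$ for which $a\Phi\in\Hom(\Lambda,\T)$ has finite order. The quotient $\Z^d/A_\Phi$ is torsion free, so the annihilator $T_\Phi$ of $A_\Phi$ is a subtorus. As $A_\Phi$ is finitely generated, there is a least $q_\Phi\geq1$ with $q_\Phi\Phi(\Lambda)\subset T_\Phi$.

Let $\Theta_{T,q}$ be the restriction of $\Theta$ to the Borel set where $(T_\Phi,q_\Phi)=(T,q)$. Let $\nu_{T,q,n}$ be the image of $\Theta_{T,q}\otimes\mu_0^{*n}$ under $(\Phi,w)\mapsto\Phi(w)$. By hypothesis, $\sum_{T,q}\nu_{T,q,n}=\nu'$ for every $n\geq1$. Along a subsequence, all the $\nu_{T,q,n}$ converge to limits $\nu_{T,q}$. Their masses do not depend on $n$, so $\sum_{T,q}\nu_{T,q}=\nu'$.

By \eqref{eq:weyl} and dominated convergence, $\hat\nu_{T,q}(a)=0$ unless $a$ annihilates $T$. Thus $\nu_{T,q}$ is $T$-invariant. It is also supported on $\{y\mid qy\in T\}$, which is a finite union of torsion cosets of $T$.
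\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stiff}]
Let $\nu$ be stationary. We first recall an argument of Furstenberg and Guivarc'h--Raugi (see~\cite[Chapter~2]{BQ}). For $a\in\Z^d$, the sequence $M_k=\hat\nu(ag_1\dotsm g_k)$ is a martingale bounded by $1$. So $(g_1\dotsm g_k)_*\nu$ converges almost surely to a random measure $\nu_\infty$, and $\nu=\EE\nu_\infty$. If $w\in\Supp(\mu^{*l})$, then
\[\mu^{*l}(w)\sum_k\EE\abs{\hat\nu(ag_1\dotsm g_kw)-M_k}^2\leq\sum_k\EE\abs{M_{k+l}-M_k}^2\leq l.\]
Hence, almost surely,
\begin{equation}\label{eq:insert}
(g_1\dotsm g_kw)_*\nu\to\nu_\infty\quad\text{for all }w\in\Gamma_\mu.
\end{equation}

Fix a trajectory satisfying \eqref{eq:insert}. For $y\in\T^d$, the map $M\mapsto g_1\dotsm g_kMy$ is an element of $\Omega$. Let $\Theta_k$ be its law when $y$ has law $\nu$, and let $\Theta$ be a limit point of $(\Theta_k)$. By \eqref{eq:insert}, the image of $\Theta$ under $\Phi\mapsto\Phi(w)$ is $\nu_\infty$ for every $w\in\Sigma$. By Lemma~\ref{lm:mixture}, $\nu_\infty$ is a convex combination of the $m_Y$.

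Let $Y^\flat$ be the complement in $Y$ of the union of all torsion cosets properly contained in $Y$. Then $m_Y(Y^\flat)=1$, and $m_{Y'}(Y^\flat)=0$ for $Y'\neq Y$. Therefore $\nu_\infty=\sum_Y\nu_\infty(Y^\flat)m_Y$. Taking expectations,
\[\nu=\sum_{Y\in\mathcal Y}f(Y)m_Y,\qquad f(Y)=\nu(Y^\flat).\]

Since $(gY)^\flat=gY^\flat$, stationarity gives $f(Y)=\int f(g^{-1}Y)\dd\mu(g)$. The set where $f$ attains its maximum is finite and stable under $g^{-1}$ for $g\in\Supp(\mu)$. It is therefore $\Gamma$-invariant. Remove it and repeat with the successive positive values of $f$. We find that $f$ is $\Gamma$-invariant and supported on finite orbits.
\end{proof}

\section{Examples}\label{sc:examples}

We now prove Theorem~\ref{thm:sharp}. In both examples, a single step larger than all the others together sends the walk close to $0$. Measures with one dominant step are a familiar device, used for instance in~\cite{FHTV} for a different purpose.

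Let $A\in\SL_d(\Z)$ be the square of the companion matrix of the Pisot polynomial $X^d-X^{d-1}-\dotsb-1$. It is diagonalisable, with one eigenvalue $\vartheta>1$ and all others in the open unit disc. So $\norm{(\vartheta-A)A^k}\ll\rho^k$ for some $\rho<1$. The number $\vartheta$ is an algebraic irrational, so the point
\[x=\vartheta e_1\bmod\Z^d\]
is Diophantine. For integer matrices $u$ and $v$,
\[uA^kvx=u(\vartheta-A)A^kve_1\bmod\Z^d.\]
Hence there is $B\geq1/\log\vartheta$ such that, for $u,v\in\SL_d(\Z)$,
\begin{equation}\label{eq:reset}
\log\norm u+\log\norm v\leq k/B\quad\Longrightarrow\quad d(uA^kvx,0)\ll e^{-k/B}.
\end{equation}
Fix a finitely supported probability measure $\mu_0$ with $\Gamma_{\mu_0}=\SL_d(\Z)$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}(i)]
Fix an integer $M\geq B(1+2\log\norm A)$ with $M\geq2$, and put $n_1=1$. We define the atoms of \emph{level} $j\geq2$ inductively. Let $T_j$ be a positive integer bounding $\log\norm g$ on $\Supp(\mu_0)$ and on the atoms of lower level. For an integer $n_j$ to be chosen, put $k_j=n_jT_j$. The atoms of level $j$ are the matrices $A^{k_jM^i}$, $1\leq i\leq j^3$, each with mass $1/(j^2n_j)$.

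Their contribution to the $\psi$-moment is at most $\frac j{n_j}\psi(n_jT_jM^{j^3}\log\norm A)$. Since $\psi(s)=o(s)$, we can choose $n_j\geq j2^jn_{j-1}$ so that this is at most $2^{-j}$. The atoms have total mass at most $\frac12$. Let $\mu$ be their sum plus the appropriate multiple of $\mu_0$.

Consider the first $n_j$ steps. The probability that some step has level greater than $j$ is at most $2^{-j}$. The probability that none has level $j$ is at most $e^{-j}$. The probability that some atom of level $j$ is drawn twice is at most $1/j$. Outside these events, let $A^k$ be the step of level $j$ with the largest exponent $k=k_jM^i$. The sum of $\log\norm g$ over the other steps is at most
\[k_j+k_j(M+\dotsb+M^{i-1})\log\norm A\leq\frac kM(1+2\log\norm A)\leq\frac kB.\]
By \eqref{eq:reset}, the walk is then within $O(e^{-k_j/B})$ of $0$ at time $n_j$. Hence $\nu_{n_j}\to\delta_0$.
\end{proof}

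\begin{proof}[Proof of Theorem~\ref{thm:sharp}(ii)]
Let $\mu=\frac12\mu_0+c\sum_{k\geq1}k^{-1-b}\delta_{A^k}$, where $c$ is the normalising constant. Then $\mu\{\log\norm g>s\}\asymp s^{-b}$. We have $\Delta_\eps(n)\asymp n^{1-b}$: the lower bound comes from a single large step, and the upper bound is the Fuk--Nagaev inequality~\cite{Nagaev}. The upper bound on the Fourier coefficients now follows from Corollary~\ref{cr:irr}(iii).

For the lower bound, consider for each $i\leq n$ the event that
\[g_i=A^k\text{ for some }k>B(\ell+1)n\quad\text{and}\quad\sum_{l\leq n,\ l\neq i}\log\norm{g_l}\leq(\ell+1)n.\]
These events are disjoint, and each has probability $\gg n^{-b}$ by the law of large numbers. By \eqref{eq:reset}, $\nu_n$ gives a mass $P\gg n^{1-b}$ to a ball of radius $O(e^{-n})$ about $0$.

Let $H=\lceil n^b\rceil$ and consider the Fej\'er kernel
\[F(y)=\sum_{\norm a_\infty<H}\ \prod_{i=1}^d\Bigl(1-\frac{\abs{a_i}}H\Bigr)\ee(ay).\]
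It is nonnegative, its coefficients sum to $H^d$, and for large $n$ it is at least $H^d/2$ on that ball. Therefore
\[\tfrac12PH^d\leq\int F\dd\nu_n\leq1+H^d\max_{0<\norm a_\infty<H}\abs{\hat\nu_n(a)}.\]
Since $PH^d\to\infty$, the maximum is at least $P/4$ for large $n$.
\end{proof}

\end{document}
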